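\documentclass{amsart}

\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\U}{\mathbb U}
\newcommand{\PP}{\mathbb P}
\newcommand{\Lie}{\mathrm{Lie}}
\newcommand{\Sol}{\mathrm{Sol}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\area}{\mathrm{area}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\eps}{\varepsilon}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}

\theoremstyle{definition}
\newtheorem{definition}{Definition}

\begin{document}
\title[A relative Bloch--Ochiai theorem]{A relative Bloch--Ochiai theorem and the Green--Griffiths--Lang conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Green--Griffiths--Lang conjecture for projective varieties of general type, of any dimension, which are fibred over a curve of positive genus with general fibre of maximal Albanese dimension. The main new ingredient concerns a family of abelian varieties over an elliptic curve which has no fixed part on any \'etale cover. We show that an entire curve in such a family, whose characteristic is bounded by a multiple of that of its projection, has algebraic image. As a corollary we obtain an algebraic criterion for Kobayashi hyperbolicity.
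\end{abstract}
\maketitle

\section{Introduction}
Let $B$ be a smooth projective complex curve of positive genus, with function field $K$. Let $X$ be a smooth projective variety of dimension at least two, and $\pi :X\to B$ a surjective morphism with connected fibres. An \emph{entire curve} is a nonconstant holomorphic map $f$ from $\C$ to a projective variety. Its characteristic is
\[
T_f(r):=\int _1^r \area (f|_{D(0,t)})\frac{dt}{t},
\]
where area is measured in a fixed projective embedding. When the target maps to $B$, we write $g$ for the projection of $f$ to $B$. We call $f$ \emph{$C$-moderate} if $g$ is nonconstant and $T_f(r)\leq CT_g(r)$ for all $r$ outside a set of finite measure. Such curves exist only when $B$ has genus one.

A variety has \emph{maximal Albanese dimension} if its Albanese map is generically finite onto its image. We say that an abelian variety $A/K$ has \emph{no \'etale fixed part} if its $\C (B')/\C$-trace is zero for every finite \'etale cover $B'\to B$. Our main result has three parts.

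\begin{theorem}\label{thm:main}
\begin{enumerate}
\item Suppose $B$ has genus one, $A/K$ has no \'etale fixed part, and $\overline{A}\to B$ is a projective model of $A$. For every $C>0$, the $C$-moderate entire curves in $\overline{A}$ lie in a finite union of algebraic curves.
\item Suppose the general fibre of $\pi$ is of general type and of maximal Albanese dimension. Then there are a constant $C$ and a proper Zariski closed subset $Z\subset X$ such that every entire curve in $X$ is either contained in $Z$ or $C$-moderate.
\item Suppose $X$ is of general type and the general fibre of $\pi$ has maximal Albanese dimension. Then a single proper Zariski closed subset of $X$ contains every entire curve in $X$.
\end{enumerate}
\end{theorem}

The proof also gives a criterion for hyperbolicity.

\begin{corollary}\label{cor:hyp}
Suppose that the generic fibre of $\pi$ admits a finite morphism to an abelian variety, and that no fibre of $\pi$ contains an entire curve. Then $X$ is Kobayashi hyperbolic if and only if it contains no curve of geometric genus one.
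\end{corollary}

Green--Griffiths \cite{GG} and Lang \cite{Lang} conjectured that the conclusion of part (3) holds for every variety of general type. For subvarieties of abelian varieties this goes back to Bloch, Ochiai and Kawamata \cite{Bloch,Ochiai,Kaw80}. When $X$ itself has maximal Albanese dimension it is due to Noguchi--Winkelmann--Yamanoi \cite{NWY07} and Yamanoi \cite{Yam15}. Other known cases include varieties with suitable big local systems \cite{CDY} and generic hypersurfaces of large degree \cite{DMR}. Very recently Guo, Hou and Xie \cite{GHX} proved the conjecture for all surfaces. Their argument starts from the fact that, on a surface, one differential equation for an entire curve determines a foliation by curves. In higher dimension the conjecture remains open in general.

To our knowledge part (3) is new in every dimension greater than two. For an example, take a non-isotrivial elliptic surface over an elliptic curve $B$, and a smooth projective model of its $n$-fold fibre power over $B$. Let $X$ be a double cover of this model, branched along any smooth and sufficiently ample divisor. Then $X$ has dimension $n+1$ and irregularity one, and part (3) applies. In dimension two we obtain a short proof, independent of \cite{GHX}, of the case of surfaces fibred over an elliptic curve.

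Part (2) is an analytic counterpart of the geometric Bombieri--Lang conjecture for covers of abelian varieties, proved by Xie--Yuan and Gao (see \cite{Xie}). We prove it with Buium's jet spaces \cite{Bui92} and Hrushovski's description of Manin kernels \cite{Hru}. The intermediate statement is a second main theorem with truncation one. For a fixed abelian variety this is due to Yamanoi \cite{Yam04} (see also \cite{NWY08}), and its use for ramified covers follows \cite{NWY07}. Analogues over function fields are proved in \cite{BuiABC,Gao}.

Part (2) gives no information about curves which grow at the same rate as their projection, and these are the subject of part (1). The Manin map turns a section of $\overline A$ over a large disc into a holomorphic function. If this function is small, then integrality of monodromy and negativity of the Lie algebra of $A$ make it extremely small, and hence small on a larger disc. This extrapolation is modelled on Gelfond's theorem on entire functions with integral values at the Gaussian integers \cite{Gel}. It forces periodicity, as in Szeg\H{o}'s theorem on power series with finitely many distinct coefficients \cite{Sze}.

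\section{Proof of part (1): the Gelfond step}
In this section $B=\C /\Gamma$, and $A$ has dimension $a>0$ and no \'etale fixed part. We write $s$ for the coordinate on $\C$ and $\partial =d/ds$. Objects on $B$ and their pullbacks to $\C$ are denoted by the same letters.

\subsection{The Manin map}
Fix a basis $\omega _1,\ldots ,\omega _a$ of $H^0(A,\Omega ^1)$. Let $L\in K[\partial ]$ be the monic operator of least order which kills the classes of all the $\omega _i$ under the Gauss--Manin connection. Choose a finite set $S\subset B$ outside which $\overline{A}$ is an abelian scheme, the $\omega _i$ form a basis, and $L$ is nonsingular.

Over $B-S$ the $\omega _i$ identify the Lie algebra with $\C ^a$. The periods then form a local system $\Lambda$, contained in the local system $\Sol$ of $\C ^a$-valued solutions of $L$. By minimality of $L$, its scalar solutions are spanned by the periods of the $\omega _i$. Thus $\Sol$ is a quotient of a sum of copies of $\Lambda _{\C}$, and is semisimple by \cite[4.2.6]{Del}. Since $\Lambda$ is a lattice in each fibre, $\Lambda _{\R}\to \Sol$ is injective. Hence
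\begin{equation}\label{eqn:summand}
\Lambda _{\R}\text{ is a direct summand of the real local system }\Sol .
\end{equation}

\begin{definition}
A \emph{section} over an open set $U\subset \C$ is a holomorphic map $\sigma :U\to \overline{A}$ lifting $U\to B$. Its \emph{Manin image} is the function $\psi (\sigma ):=L(\log \sigma )$ on $U-S$, where $\log \sigma$ is any local lift of $\sigma$ to the Lie algebra.
\end{definition}

The sections over $U$ form a group. The map $\psi$ is additive and commutes with translation by $\Gamma$. By Manin \cite{Man}, on each standard affine chart of a projective embedding of $A$, the function $\psi (\sigma )$ is a fixed polynomial over $K$ in the coordinates of $\sigma$ and their derivatives. In particular its poles along $S$ have order at most some $N$ independent of $\sigma$.

We regard $\psi (\sigma )$ as a holomorphic section of $\mathcal{O}(NS)^a$, and write $\| \psi (\sigma )\|$ for its norm in a smooth metric pulled back from $B$. There is a constant $c_0$ such that, for all $\sigma$ and $s_0$,
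\begin{equation}\label{eqn:qsh}
\log \| \psi (\sigma )\| +c_0|s-s_0|^2\text{ is subharmonic.}
\end{equation}

\begin{lemma}\label{lem:size}
There is a constant $c_1$ such that $\| \psi (\sigma )(s)\| ^2\leq c_1\area (\sigma |_{D(s,1)})$ for every $s$ and every section $\sigma$ over $D(s,1)$.
\end{lemma}
\begin{proof}
The area in question is bounded below by a positive constant. By the maximum principle on small circles around the points of $S$, it is enough to bound $\psi (\sigma )$ at the centre of a small disc of fixed radius whose distance from $S$ is bounded below. On such a disc write $\log \sigma =\sum \beta _i\lambda _i$, with $\lambda _i$ a bounded basis of $\Lambda$ and $\beta _i$ real. The Dirichlet integrals of the $\beta _i$ are bounded by a multiple of the area. Choose the branch of the logarithm for which the $\beta _i$ have mean value in $[0,1)$. The Poincar\'e inequality bounds the $L^2$ norm of $\log \sigma$, and Cauchy's estimates finish the proof.
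\end{proof}

The second half of the next lemma is a form of Fujita's decomposition \cite{Fuj}. It is the only place where the hypothesis on $A$ is used.

\begin{lemma}\label{lem:neg}
The Lie algebra over $B-S$ extends to a vector bundle $\mathcal{L}$ on $B$ with the following properties.
\begin{enumerate}
\item If a section over $U$ has a single valued logarithm $\rho$ on $U-S$, then $\rho$ extends to a holomorphic section of $\mathcal{L}$ over $U$.
\item There are a smooth metric on $\mathcal{L}$ and a constant $c>0$ such that $\log \| \rho \| -c|s-s_0|^2$ is subharmonic, for every $s_0$ and every local holomorphic section $\rho$ of $\mathcal{L}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose a Galois cover $B'\to B$ over which $A$ is semistable, and let $\mathcal{N}$ be the N\'eron model over $B'$. Let $\mathcal{L}$ be the sheaf of Galois invariants in the direct image of $\Lie (\mathcal{N})$. Fix a polarisation of $A$. Near a point of $B'$ with parameter $t$, there is a frame of $\Lie (\mathcal{N})$ in which the period matrix is $(\Delta \;\; \tau )$, with $\Delta$ constant and $\tau =\frac{\log t}{2\pi i}Q+\tau _0(t)$. Here $Q$ is constant, $\tau _0$ is holomorphic, and $\mathrm{Im}\, \tau$ is bounded below by a positive definite matrix. It follows that periods invariant under local monodromy extend holomorphically, and that the Hodge metric $(\mathrm{Im}\, \tau )^{-1}$ is bounded above in this frame.

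Near a point of $B'$, a positive multiple $n\sigma$ of any section lies in the identity component of $\mathcal{N}$, and so has a holomorphic logarithm. This differs from $n\rho$ by an invariant period, which proves (1).

For (2) it suffices to show that every nonzero subbundle of $\mathcal{L}$ has negative degree. Indeed $\mathcal{L}^\vee$ is then ample \cite{Har}, and so has a Griffiths positive metric \cite{CF}. Let $\xi _1,\ldots ,\xi _r$ be a local frame of a subbundle. In the Hodge metric, $\log \| \xi _1\wedge \cdots \wedge \xi _r\|$ is subharmonic outside $S$ and bounded above near $S$. It is therefore subharmonic everywhere. Thus the subbundle has degree at most zero, with equality only if these functions are harmonic.

A subbundle of degree zero would consequently be semistable, and would contain a line subbundle $M$ of degree zero \cite{Ati}. By the previous paragraph, the Hodge metric on $M$ extends to a smooth flat metric over all of $B$. By Griffiths' curvature formula, the second fundamental form of $M$ vanishes and the adjoint of the Higgs field kills $M$. Hence $M$, with its unitary connection, defines a rank one local subsystem of $\Lambda _{\C}$ whose monodromy factors through $\pi _1(B)$. This monodromy is finite by \cite[4.2.8]{Del}. So $\Lambda$ has nonzero invariants on an \'etale cover of $B$. By the theorem of the fixed part $A$ has nonzero trace there, a contradiction.
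\end{proof}

\subsection{Extrapolation}
From now on $c$ denotes the constant of Lemma \ref{lem:neg}.

\begin{lemma}\label{lem:decay}
There are constants $\eps \in (0,1)$, $R_0$, $c_2$ and a positive integer $m$ with the following property. Let $\sigma$ be a section over $D(s_0,R)$, with $R\geq R_0$ and $\| \psi (\sigma )\| \leq \eps$. Then throughout this disc
\[
\log \| \psi (\sigma )(s)\| \leq -c(R^2-|s-s_0|^2)+c_2R.
\]
Moreover, if $\psi (\sigma )=0$ then $m\sigma =0$.
\end{lemma}
\begin{proof}
We first show that $L$ is injective on $H^0(D(0,R_1),\mathcal{L})$ for $R_1$ large. The kernels are finite dimensional and decrease with $R_1$. They therefore stabilise to a finite dimensional space of sections over $\C$, on which $\Gamma$ acts. If this space were nonzero it would contain a common eigenvector $\rho$, and then $\log \| \rho (s)\| \leq O(1+|s|)$. The subharmonic function $\log \| \rho \| -c|s|^2$ would tend to $-\infty$ at infinity, which is impossible.

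Choose $d$ such that the discs $D(\lambda ,d)$ with $\lambda \in \Gamma$ cover $\C$. We may assume $R_1\geq d$. Put $U=D(0,R_1+2d)$, and let $\sigma$ be a section over $U$ with $\| \psi (\sigma )\| \leq \eps$. Fix a base point in $U-S$ and finitely many loops generating $\Pi =\pi _1(U-S)$. Let $\ell$ be a branch of $\log \sigma$ at the base point, and let $\ell _1$ be the solution of $L\ell _1=\psi (\sigma )$ with zero initial conditions.

Since $\ell -\ell _1\in \Sol$, the cocycle $\gamma \mapsto \gamma \ell -\ell \in \Lambda$ has the same class in $H^1(\Pi ,\Sol )$ as $\gamma \mapsto \gamma \ell _1-\ell _1$. The latter is $O(\eps )$ on the generators. By \eqref{eqn:summand}, the map $H^1(\Pi ,\Lambda )\to H^1(\Pi ,\Sol )$ has discrete image and finite kernel. Let $m$ be the order of the kernel. For $\eps$ small it follows that $m\sigma$ has a single valued logarithm $\rho$. By Lemma \ref{lem:neg},
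\[
\rho \in H^0(U,\mathcal{L}),\qquad L\rho =m\psi (\sigma ).
\]
If $\psi (\sigma )=0$, then $\rho =0$ and $m\sigma =0$.

We claim that $\| \rho \|$ is bounded on $D(0,d)$ independently of $\sigma$. Write $\rho =m\ell _1+\ell _2$ with $\ell _2\in \Sol$. Suppose the norm $|\ell _2|$ tends to infinity along a sequence of sections. Then a subsequence of $\rho /|\ell _2|$ converges locally uniformly on $U-S$, and hence on $U$ by the maximum principle. The limit is a nonzero section of $\mathcal{L}$ killed by $L$, contrary to the choice of $R_1$. So $\ell _2$ is bounded, and the maximum principle gives the claim.

Now let $\sigma$ be as in the lemma. Apply this construction on each translate $\lambda +U$ contained in $D(s_0,R)$. If $|\lambda -\lambda '|<2d$, the two logarithms agree on $D(\lambda ,R_1)$, by injectivity of $L$. They therefore glue to a uniformly bounded section $\rho$ of $\mathcal{L}$ over $D(s_0,R')$, where $R'=R-O(1)$. By Lemma \ref{lem:neg} and the maximum principle,
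\[
\log \| \rho (s)\| \leq -c(R'^2-|s-s_0|^2)+O(1).
\]
Cauchy's estimates, together with the maximum principle near $S$, bound $\| \psi (\sigma )(s)\|$ by a multiple of $\sup _{D(s,1)}\| \rho \|$. This proves the inequality for $|s-s_0|\leq R'-1$. On the remaining annulus its right hand side is positive once $c_2$ is large.
\end{proof}

\begin{lemma}\label{lem:spread}
After enlarging $R_0$, there are $\eta ,\delta >0$ with the following property. Let $\sigma$ be a section over $D(s_0,2R)$, with $R\geq R_0$ and $\log \| \psi (\sigma )\| \leq \delta R^2$. If $\| \psi (\sigma )\| \leq \eps$ on $D(s_0,R)$, then the same holds on $D(s_0,e^{\eta}R)$.
\end{lemma}
\begin{proof}
Let $M(t)$ be the maximum of $R^{-2}\log \| \psi (\sigma )\|$ on the circle $|s-s_0|=Re^t$. By \eqref{eqn:qsh}, $M(t)+c_0e^{2t}$ is convex. If $\eta$ is small and $R_0$ is large in terms of $\eta$, then $M(3\eta )\leq \delta$, and $M(-\eta )\leq -c\eta$ by Lemma \ref{lem:decay}. Any $t\in [-\eta ,\eta ]$ is a convex combination of $-\eta$ and $3\eta$ in which $-\eta$ has weight at least $1/2$. Hence
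\[
M(t)\leq -c\eta /2+\delta +O(\eta ^2),
\]
with implied constant depending only on $c_0$. Choosing $\eta$ and then $\delta$ small gives $M(t)\leq -c\eta /4$, which is enough for $R_0$ large.
\end{proof}

For $b>0$, let $\Psi _b$ be the set of functions $\psi (\sigma )$, where $\sigma$ is a section over $\C$ satisfying $\| \psi (\sigma )(s)\| \leq b(1+|s|)$ for all $s$.

\begin{lemma}\label{lem:finite}
The set $\Psi _b$ is finite.
\end{lemma}
\begin{proof}
Choose $R\geq R_0$ such that $\log (2b(1+2R'))\leq \delta R'^2$ for all $R'\geq R$. If $\Psi _b$ were infinite, Montel's theorem would give two distinct elements whose difference has norm at most $\eps$ on $D(0,R)$. By repeated use of Lemma \ref{lem:spread}, this bound holds on all of $\C$. Lemma \ref{lem:decay}, applied to larger and larger discs, shows that the difference is zero.
\end{proof}

\subsection{Large discs in an entire curve}
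We use an $L^2$ variant of the Wiman--Valiron method \cite{Hay} to find sections over large discs inside a moderate curve. We write $T(r,\Phi )$ for the Nevanlinna characteristic of a meromorphic function $\Phi$.

\begin{lemma}\label{lem:discs}
Let $f:\C \to \overline{A}$ be $C$-moderate, and let $G:\C \to \C$ lift $g$. Let $\Phi _1,\ldots ,\Phi _q$ be nonzero meromorphic functions with $T(r,\Phi _i)=O(T_g(r))$ outside a set of finite measure. There are constants $C_1$ and $C_2$, the first depending only on $C$ and $\overline{A}$, with the following property. For every $\kappa \geq 1$ there are points $z_j$ with $s_j:=G(z_j)\to \infty$, and branches $\gamma _j$ of $G^{-1}$ on $s_j\cdot D(\kappa ,\kappa -\frac14)$ with $\gamma _j(s_j)=z_j$, such that:
\begin{enumerate}
\item the section $\sigma _j:=f\circ \gamma _j$ has area $O_{\kappa}(|s_j|^2)$, and its area over $D(s_j,|s_j|/2)$ is at most $C_1|s_j|^2$;
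\item $\log |\Phi _i(z_j)|\geq -C_2|s_j|^2$ for all $i$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $G=\sum a_nz^n$, and let $I(t)=\sum |a_n|^2e^{2nt}$ be the mean of $|G|^2$ on $|z|=e^t$. Then $T_g(e^t)\leq c_BI(t)$, with $c_B$ depending only on $B$. So there is a set $\mathcal{E}\subset [0,\infty )$ of finite measure outside which $T_f(e^t)\leq Cc_BI(t)$ and $T(e^t,1/\Phi _i)=O(I(t))$.

The function $\nu =I'/(2I)$ is positive and nondecreasing. Hence $\chi =|(1/\nu )'|+1_{\mathcal{E}}$ is integrable on $[0,\infty )$. By the Hardy--Littlewood maximal inequality there are $t_j\notin \mathcal{E}$ tending to infinity such that
\[
\int _{t_j}^{t_j+\tau}\chi \leq \tau /j\quad \text{for all }\tau >0.
\]
Put $\nu _j=\nu (t_j)$ and $I_j=I(t_j)$. For fixed $u\geq 0$ and large $j$ we get $\nu _j\leq \nu (t_j+u/\nu _j)\leq \nu _j/(1-u/j)$, and so
\begin{equation}\label{eqn:mgf}
I(t_j+u/\nu _j)/I_j\to e^{2u}.
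\end{equation}
Also, the interval $[t_j+(u+1)/\nu _j,\,t_j+(u+2)/\nu _j]$ is not contained in $\mathcal{E}$. Therefore, for large $j$,
\begin{equation}\label{eqn:area}
\area (f|_{D(0,e^{t_j+u/\nu _j})})\leq \nu _jT_f(e^{t_j+(u+1)/\nu _j})\leq 2Cc_Be^{2u+4}\nu _jI_j.
\end{equation}

Regard $n$ as a random variable with law $|a_n|^2e^{2nt_j}/I_j$. Then \eqref{eqn:mgf} says that the expectation of $e^{2un/\nu _j}$ tends to $e^{2u}$. Thus $n/\nu _j$ tends to $1$ in probability, with bounded exponential moments. Put $\phi _{\theta}(\zeta )=\exp (t_j+i\theta +\zeta /\nu _j)$. Parseval's identity gives, uniformly for bounded $\zeta$,
\begin{equation}\label{eqn:WV}
\int _0^{2\pi}|G(\phi _{\theta}(\zeta ))-e^{\zeta}G(\phi _{\theta}(0))|^2d\theta =o(I_j).
\end{equation}

Choose $u$ so that the principal logarithm maps the closure of $D(\kappa ,\kappa -\frac14)$ into $D(0,u)$. We list five nonnegative functions of $\theta$, each with a positive upper bound for its mean.
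\begin{itemize}
\item The constant $I_j$ has mean $I_j$.
\item The area of $f\circ \phi _{\theta}$ on $D(0,1)$ has mean at most $Cc_Be^6I_j$, by \eqref{eqn:area} and Fubini's theorem.
\item The area of $f\circ \phi _{\theta}$ on $D(0,u)$ has mean $O_u(I_j)$, for the same reason.
\item The integral over $\zeta \in D(0,u+1)$ of the integrand of \eqref{eqn:WV} has mean $o(I_j)$.
\item The function $\sum _i\log ^+|1/\Phi _i(\phi _{\theta}(0))|$ has mean $O(I_j)$, with a constant independent of $u$.
\end{itemize}
Divide each function by its bound and add. The sum has mean at most $5$, while $|G(\phi _{\theta}(0))|^2/I_j$ has mean $1$. So for some $\theta$ the sum is at most $5|s_j|^2/I_j$, where $z_j=\phi _{\theta}(0)$ and $s_j=G(z_j)$.

For these choices $s_j\to \infty$, assertion (2) holds, and $G\circ \phi _{\theta}/s_j$ converges to $e^{\zeta}$ locally uniformly on $D(0,u+1)$. For large $j$ this function has an inverse branch on $D(\kappa ,\kappa -\frac14)$ sending $1$ to $0$, and these branches converge uniformly to the principal logarithm. They define $\gamma _j$. Since the logarithm maps the closure of $D(1,\frac12)$ into $D(0,1)$, assertion (1) follows.
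\end{proof}

\subsection{Proof of Theorem \ref{thm:main} part (1)}
We begin by defining the algebraic curves. Suppose $\sigma _j$ are sections as in Lemma \ref{lem:discs}. Call $\lambda \in \Gamma \cap D(s_j,|s_j|/4)$ \emph{good} if
\[
\area (\sigma _j|_{D(\lambda ,r)})\leq C_3r^2\quad \text{for }1\leq r\leq |s_j|/4.
\]
By Vitali's covering lemma, the number of these lattice points which are not good is $O(C_1|s_j|^2/C_3)$. Fix $C_3$, depending only on $C$ and $\overline{A}$, so that at least two thirds of them are good for large $j$. Put $b=(c_1C_3)^{1/2}$. By Lemma \ref{lem:size}, every good $\lambda$ satisfies
\begin{equation}\label{eqn:linear}
\| \psi (\sigma _j)(\lambda +s)\| \leq b(1+|s|)\quad \text{for }|s|\leq |s_j|/5.
\end{equation}

Let $\mathcal{P}$ be the set of $\Gamma$-translates of those elements of $\Psi _b$ which are invariant under a finite index subgroup of $\Gamma$. It is finite by Lemma \ref{lem:finite}. For $p\in \mathcal{P}$ choose a section $\sigma _p$ over $\C$ with $\psi (\sigma _p)=p$. By the last assertion of Lemma \ref{lem:decay}, $m\sigma _p$ is doubly periodic, so its image is an algebraic curve. Let $Y$ be the closure of the preimage of these curves under multiplication by $m$ over $B-S$. This is a finite union of curves, depending only on $C$ and $\overline{A}$.

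Suppose that $f$ is $C$-moderate and not contained in $Y$. Define $\psi _f=L(\log f)$, where $\partial$ acts as $G'(z)^{-1}d/dz$. If $\psi _f=p\circ G$ for some $p\in \mathcal{P}$, then Lemmas \ref{lem:discs} and \ref{lem:decay} give $m\sigma _j=m\sigma _p$, so that $f$ lies in $Y$. Hence each $\psi _f-p\circ G$ has a nonzero coordinate. Its characteristic is $O(T_g)$ outside a set of finite measure, because the coordinates of $p$ are elliptic functions and $\psi _f$ is a rational expression in the coordinates of $f$ and their derivatives.

Take for the $\Phi _i$ these coordinates, together with $v\circ g$, where $v\in K^{\times}$ vanishes to order at least $N$ along $S$. Lemma \ref{lem:discs} provides a constant $C_2$. Choose $\kappa \geq 1$ with $c(\kappa -\frac34)>3C_2$, and let $\sigma _j$ be the corresponding sections. The norm of a section of $\mathcal{O}(NS)^a$ is at least a constant times $\min (1,|v|)$ times the absolute value of any of its coordinates. So for large $j$
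\begin{equation}\label{eqn:lower}
\log \| \psi (\sigma _j)(s_j)-p(s_j)\| \geq -3C_2|s_j|^2\quad \text{for all }p\in \mathcal{P}.
\end{equation}

Next we find an element of $\mathcal{P}$ which is close to $\psi (\sigma _j)$ somewhere. Partition $\Gamma \simeq \mathbb{Z}^2$ into square blocks of side $l=2\# \Psi _b+1$. For large $j$ there is a block at least half of whose points are good. Write its set of good points as $\lambda _j+\Sigma$ with $0\in \Sigma$. After passing to a subsequence, $\Sigma$ does not depend on $j$.

The sections $\sigma _j(\lambda _j+\cdot )$ have locally bounded area. By Gromov compactness a subsequence converges, locally uniformly outside a discrete set, to a section $\sigma _{\infty}$ over $\C$. By the maximum principle their Manin images converge locally uniformly on $\C$ to $\psi _{\infty}=\psi (\sigma _{\infty})$. By \eqref{eqn:linear}, $\psi _{\infty}(\mu +\cdot )$ lies in $\Psi _b$ for every $\mu \in \Sigma$. Since $\# \Sigma \geq l^2/2$, more than $l$ of these translates coincide. A line contains at most $l$ points of a block, so $\psi _{\infty}$ has two independent periods in $\Gamma$. Thus $p_j:=\psi _{\infty}(\cdot -\lambda _j)$ belongs to $\mathcal{P}$.

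Finally we extrapolate. Put $\chi _j=\psi (\sigma _j)-p_j=\psi (\sigma _j-\sigma _{p_j})$. For any fixed $R$ we have $\| \chi _j\| \leq \eps$ on $D(\lambda _j,R)$ when $j$ is large. Moreover $\| \chi _j(\lambda _j+s)\| \leq 2b(1+|s|)$ for $|s|\leq |s_j|/5$. Repeated use of Lemma \ref{lem:spread} gives $\| \chi _j\| \leq \eps$ on $D(\lambda _j,|s_j|/10)$.

Let $D_j=s_j\cdot D(\kappa ,\kappa -\frac12)$, which contains $\lambda _j$. By Lemma \ref{lem:size}, $\| \chi _j\| =O(|s_j|)$ within distance $|s_j|/10$ of $D_j$. Lemma \ref{lem:spread} therefore applies with $R=|s_j|/20$ at every centre in $D_j$. It shows that the bound $\| \chi _j\| \leq \eps$ on a disc of this radius persists when the centre is moved by at most $(e^{\eta}-1)R$. Hence the bound holds on all of $D_j$. Lemma \ref{lem:decay} now gives
\begin{align*}
\log \| \chi _j(s_j)\| &\leq -c\left( (\kappa -\tfrac12)^2-(\kappa -1)^2\right) |s_j|^2+O(|s_j|)\\
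&=-c(\kappa -\tfrac34)|s_j|^2+O(|s_j|).
\end{align*}
This contradicts \eqref{eqn:lower}, and part (1) is proved. \qed

\section{Proof of part (2): the Bloch--Ochiai step}\label{sec:BO}
Now let $A$ be the Albanese variety of the generic fibre $X_K$. A zero cycle of positive degree gives a morphism $\alpha :X_K\to A$, generically finite onto its image, such that differences of points of the image generate $A$. Entire curves lift to finite \'etale covers, so in proving parts (2) and (3) we may replace $B$ by such a cover. When $B$ has genus one, we choose a cover on which the trace of $A$ has the largest possible dimension. After an isogeny we then have
\begin{equation}\label{eqn:split}
A=A_c\times A',
\end{equation}
where $A_c$ is constant and $A'$ has no \'etale fixed part.

\subsection{A differential field with a height}
Let $k_0\subset \C$ be a countable algebraically closed field over which all these data are defined, including $ds$ and the operator $L$ for $A'$ in genus one. Put $K_0=k_0(B)$. Choose proper closed subsets $Z_1\subset Z_2\subset \cdots$ of $X$ such that every proper closed subset defined over $k_0$ lies in one of them. We may assume that, outside $Z_1$, the map $\alpha$ is a quasi-finite morphism to an abelian scheme.

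Suppose part (2) is false. Then there are entire curves $f_n\not\subset Z_n$, with projections $g_n$, such that $T_{f_n}(r)>nT_{g_n}(r)$ on a set of infinite measure. Either $g_n$ or $\alpha \circ f_n$ is a nonconstant map to a complex torus, so $T_{f_n}(r)$ grows at least like $r^2$.

Fix a nonprincipal ultrafilter, and consider the ultrapower of the field of meromorphic functions on $\C$, with the derivation $d/dz$. The sequence $(f_n)$ embeds $k_0(X)$ into this ultrapower. Let $F$ be the differential subfield generated by the image. It is countable. We represent each $\phi \in F$ by the sequence $(\phi _n)$ obtained by evaluating a fixed differential rational expression along $f_n$.

For fixed $n$, the error terms in the first main theorem and in the lemma on the logarithmic derivative are $o(T_{f_n}(r))$ outside a set of finite measure. By a diagonal argument, we may choose radii $r_n\geq 1$ such that $T_n:=T_{f_n}(r_n)$ tends to infinity, $T_{g_n}(r_n)=o(T_n)$, and these error terms are $o(T_n)$ for every element of $F$. We include among the error terms the constant in the comparison of $T(r,\phi _n)$ with $T_{f_n}$ for $\phi \in k_0(X)$, the corresponding constant for $g_n$ and $\phi \in K_0$, and $\log ^+|\phi _n|$ when $\phi _n$ is constant. Taking limits along the ultrafilter, define
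\[
h(\phi ):=\lim T(r_n,\phi _n)/T_n,\qquad F_0:=\{ \phi \in F:h(\phi )=0\} .
\]
We call a quantity \emph{negligible} if its quotient by $T_n$ has limit zero.

The usual inequalities for characteristics show that $h$ is finite, that $h(\phi ')\leq 2h(\phi )$, and that $F_0$ is a differential subfield which is algebraically closed in $F$. It contains $K_0$ and the constants of $F$. The curves $f_n$ define a point $x\in X_{K_0}(F)$ which is generic over $K_0$. By our normalisation, $x$ is not defined over $F_0$.

\begin{proposition}\label{prop:moving}
Let $W/F_0$ be a smooth projective geometrically integral variety of positive dimension, with a morphism to $A_{F_0}$ which is generically finite onto its image. If some point of $W(F)$ is generic over $F_0$, then $W$ is not of general type.
\end{proposition}

Part (2) follows from this proposition. Let $W$ be a resolution of the Zariski closure of $x$ over $F_0$. It has positive dimension, is geometrically integral because $F_0$ is algebraically closed in $F$, and maps generically finitely to $A$. Since $x$ is generic over $K_0$, this closure is the generic member of a family of subvarieties covering $X_{K_0}$. The general member of a covering family in a variety of general type is of general type, and we have a contradiction.

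We shall use the formalism of Weil functions \cite{Voj}, with coefficients in $F_0$. Let $w\in W(F)$ be generic over $F_0$, and let $D$ be a divisor on $W$. Evaluating equations for $D$ along representatives of $w$ gives a Weil function on $|z|=r_n$ and a multiplicity at each point of the disc. A change of equations alters the former by at most a constant plus a sum of terms $\log ^+|\phi _n|$, and the latter by at most the pole orders of the $\phi _n$, for finitely many $\phi \in F_0$.

Dividing by $T_n$ and taking limits, we obtain a well defined proximity $m_D(w)$, counting function $N_D(w)$ and height $h_D(w)=m_D(w)+N_D(w)$. The height is additive and functorial, and depends only on the linear equivalence class of $D$. For effective $D$ we also have the count without multiplicity $\overline{N}_D(w)$. It is functorial, depends only on the support of $D$, and satisfies
\[
0\leq \overline{N}_D(w)\leq N_D(w)\leq h_D(w).
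\]
If $D$ is big then $h_D(w)>0$, because a multiple of $D$ is linearly equivalent to the sum of a very ample and an effective divisor, and $w\notin W(F_0)$.

\subsection{Manin kernels}
For $y=(y_0:\cdots :y_M)\in \PP ^M(F)$ and $y_i\neq 0$, let $R_i\subset F$ be the $F_0$-algebra generated by the $y_l/y_i$ and all their derivatives. We say that a point of the circle $|z|=r_n$ is \emph{of type $i$} if all the $|y_l/y_i|$ are at most $1$ there. A point of the disc is \emph{of type $i$} if all the $y_l/y_i$ are holomorphic there. Every point has at least one type.

\begin{lemma}\label{lem:small}
If $\phi \in R_i$, then the points of type $i$ contribute negligibly to the proximity and counting functions of the poles of $\phi$. In particular $\bigcap _iR_i=F_0$.
\end{lemma}
\begin{proof}
Write $\phi$ as a polynomial in the generators. At points of the disc of type $i$, its poles come from the coefficients. At points of the circle of type $i$, each nonzero $t=y_l/y_i$ satisfies $|t^{(j)}|\leq |t^{(j)}/t|$, and the lemma on the logarithmic derivative applies.
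\end{proof}

Let $\U$ be a differential closure of $F$, and $\mathcal{C}$ its field of constants. Since $\mathcal{C}$ is algebraic over the constants of $F$, it lies in the algebraic closure $\overline{F}_0$ of $F_0$ in $\U$. For an abelian variety $H$ over $\U$, the \emph{Manin kernel} $H^{\sharp}$ is the Kolchin closure of the torsion subgroup of $H(\U )$. Homomorphisms preserve Manin kernels. We need the following results, for which see also \cite{Bou,Mar}.

\begin{theorem}[Buium \cite{Bui92,Bui94}, Hrushovski \cite{Hru}]\label{thm:kernel}
\begin{enumerate}
\item The group $H^{\sharp}$ is connected, finite dimensional and Zariski dense. It is the kernel of a homomorphism $H(\U )\to \U ^q$ given on each affine chart by differential polynomials, with coefficients in any differential field of definition of $H$. The preimage of a Manin kernel under an isogeny is the Manin kernel.
\item Let $H=H_0\times H_1$, where $H_0$ is defined over $\mathcal{C}$ and $H_1$ has zero $\U /\mathcal{C}$-trace. Then $H^{\sharp}=H_0(\mathcal{C})\times H_1^{\sharp}$. Every irreducible Kolchin closed subset of $H^{\sharp}$ has the form $V_0(\mathcal{C})\times (p+H_2^{\sharp})$, where $V_0\subset H_0$ is a subvariety defined over $\mathcal{C}$ and $H_2\subset H_1$ is an abelian subvariety.
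\end{enumerate}
\end{theorem}

Assertion (2) expresses the fact that $H_1^{\sharp}$ is one-based and orthogonal to the constants. The previous section supplies a version of Manin's theorem of the kernel for the field $F$.

\begin{lemma}\label{lem:manin}
We have $A^{\sharp}\cap A(F)\subset A(F_0)$.
\end{lemma}
\begin{proof}
If $g_n$ is constant for almost all $n$, then $A$ is defined over the constants, and $A^{\sharp}=A(\mathcal{C})$. Otherwise $B$ has genus one, and the same argument applies to the factor $A_c$ of \eqref{eqn:split}.

Let $y\in A'^{\sharp}\cap A'(F)$, represented by entire curves $y_n$ lying over $g_n$. The map $y\mapsto L(\log y)$ is given by differential polynomials and kills torsion points, so it kills $A'^{\sharp}$. Thus $L(\log y_n)=0$ for almost all $n$. By Bloch's theorem, a nonconstant entire function has inverse branches on arbitrarily large discs. Applying this to a lift of $g_n$, and then using Lemma \ref{lem:decay}, we get $my_n=0$. So $y$ is torsion, hence algebraic over $F_0$, hence defined over $F_0$.
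\end{proof}

Let $H\subset A_{F_0}$ be a nonzero abelian subvariety. We call $y\in H(F)$ \emph{nondegenerate} if $\varphi (y)\notin H(F_0)$ for every nonzero endomorphism $\varphi$ of $H$ over $F_0$.

\begin{lemma}\label{lem:simple}
If $y$ is nondegenerate, then $y+H^{\sharp}$ is defined over $F_0$, and has no nonempty proper Kolchin closed subset defined over $\overline{F}_0$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:small}, the homomorphism of Theorem \ref{thm:kernel}(1) sends $y$ into $F_0^q$. This proves the first assertion.

Suppose that $V$ is a proper irreducible closed subset of $y+H^{\sharp}$ defined over $\overline{F}_0$. We claim that there are a surjective homomorphism $\beta :H\to H'\neq 0$ over $\overline{F}_0$ and a point $p\in H'(\overline{F}_0)$ such that $\beta (y)-p\in H'^{\sharp}$. To prove this we may pull back along an isogeny, and so assume that $H=H_0\times H_1$ as in Theorem \ref{thm:kernel}(2). Then
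\[
V=(p_0+V_0(\mathcal{C}))\times (p_1+H_2^{\sharp}),\qquad (p_0,p_1)\in y+H^{\sharp}.
\]
If $H_2\neq H_1$, take $H'=H_1/H_2$. The image of $V$ in $H'$ is a single point $p$, which is therefore defined over $\overline{F}_0$. Otherwise $V_0\neq H_0$, and we let $H'$ be the quotient of $H_0$ by the stabiliser of $V_0$. Both $V_0$ and $p_0+V_0$ are defined over $\overline{F}_0$, the latter being the Zariski closure of the projection of $V$. So the image $p$ of $p_0$ in $H'$ is defined over $\overline{F}_0$. This proves the claim.

Let $\beta ^{\dagger}:H'\to H$ be a positive integer multiple of the adjoint of $\beta$ with respect to polarisations. The endomorphism $\beta ^{\dagger}\beta$ has positive trace, and $\beta ^{\dagger}\beta (y)-\beta ^{\dagger}(p)\in H^{\sharp}$. The fields $F$ and $\overline{F}_0$ are linearly disjoint over $F_0$, so $\Gal (\overline{F}_0/F_0)$ acts on their compositum by differential automorphisms fixing $F$. Sum the conjugates of the last relation over a finite Galois extension containing its coefficients. We obtain an endomorphism $\varphi$ over $F_0$, of positive trace, and a point $p'\in H(F_0)$ with $\varphi (y)-p'\in H^{\sharp}$. By Lemma \ref{lem:manin}, $\varphi (y)\in H(F_0)$, contrary to nondegeneracy.
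\end{proof}

Fix a projective embedding of $H$ over $F_0$, with no coordinate identically zero, and let $U_i\subset H$ be the standard affine charts.

\begin{lemma}\label{lem:rings}
A nondegenerate point $y$ is generic in $H$ over $F_0$. Each $R_i$ is a finitely generated $F_0$-algebra, smooth over $U_i$, with no nonzero proper differential ideal.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:simple}, the Kolchin closure of $y$ over $F_0$ is $y+H^{\sharp}$, which is Zariski dense. So $y$ is generic, and $R_i$ is the differential coordinate ring of $(y+H^{\sharp})\cap U_i$. By the differential Nullstellensatz, a nonzero proper differential ideal would define a nonempty subset whose Kolchin closure contradicts Lemma \ref{lem:simple}.

Let $J^lH$ be Buium's $l$th jet group. The Zariski closure $V_l$ of the image of $y+H^{\sharp}$ in $J^lH$ is a coset of an algebraic subgroup, and its dimension is bounded independently of $l$. The projection $V_{l+1}\to V_l$ is a torsor under a subgroup of a vector group. It is therefore smooth, and is an isomorphism for large $l$. For such $l$, the spectrum of $R_i$ is the preimage of $U_i$ in $V_l$.
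\end{proof}

\subsection{Proof of Proposition \ref{prop:moving}}
The remaining ingredient is the second main theorem with truncation one.

\begin{lemma}\label{lem:smt}
If $y\in H(F)$ is nondegenerate and $D\subset H$ is a reduced hypersurface section over $F_0$, then $h_D(y)=\overline{N}_D(y)$.
\end{lemma}
\begin{proof}
Let $D$ be cut out by a form $Q$ of degree $e$, and put $u_i=Q(y)/y_i^e\in R_i$. By Lemma \ref{lem:rings}, $u_i$ generates the unit differential ideal. So for some $l$ there are $b_{ij}\in R_i$ with
\[
\frac{1}{u_i}=\sum _{j=0}^lb_{ij}\frac{u_i^{(j)}}{u_i}.
\]
Apply Lemma \ref{lem:small} and the lemma on the logarithmic derivative at the points of type $i$. We find that $m_D(y)=0$, and that multiplicity in excess of $l$ contributes negligibly to $N_D(y)$. It remains to prove that $\nu _i=0$, where $\nu _i$ is the normalised count, without multiplicity, of the points of type $i$ at which $u_i$ has a multiple zero.

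Let $d=\dim R_i$ and $I=(u_i,u_i')\subset R_i$. By smoothness the divisor of $u_i$ is reduced. If $u_i'$ vanished on one of its components, the ideal of that component would be a differential ideal. Hence $I$ is the unit ideal or has codimension at least two.

Fix generators of $R_i$, and let $P_k$ be the $F_0$-span of the monomials of degree at most $k$ in them. Then $\dim P_k$ is at least a positive multiple of $k^d$, while the image of $P_k$ in $R_i/I$ has dimension $O(k^{d-2})$. There is a constant $c_3$ such that every $\phi \in P_k$ satisfies $\phi '\in P_{k+c_3}$ and $h(\phi )\leq c_3k$.

Fix a positive integer $M$, and impose on $\phi \in P_k$ the successive conditions
\[
\phi ^{(j)}\in I,\qquad 0\leq j<Mk.
\]
By the Leibniz rule, each condition is $F_0$-linear on the subspace defined by the earlier ones. Together they have codimension $O_M(k^{d-1})$, so for large $k$ there is a nonzero solution $\phi$. Write each of these $\phi ^{(j)}$ as an $R_i$-linear combination of $u_i$ and $u_i'$. Away from the poles of finitely many elements of $F_0$, we see that $\phi$ vanishes to order at least $Mk$ at every point counted by $\nu _i$. The first main theorem gives $Mk\nu _i\leq h(\phi )\leq c_3k$. As $M$ is arbitrary, $\nu _i=0$.
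\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:moving}]
Let $w\in W(F)$ be generic. Let $H\subset A_{F_0}$ be an abelian subvariety of least dimension such that the image of $w$ in $A/H$ is defined over $F_0$. It is nonzero because $\dim W>0$. Compose $W\to A$ with a homomorphism $A\to H$ which restricts to an isogeny on $H$. Since $W$ maps into a fibre of $A\to A/H$, the resulting morphism $\beta :W\to H$ is generically finite onto its image. By minimality of $H$, and because $F_0$ is algebraically closed in $F$, the point $y=\beta (w)$ is nondegenerate. By Lemma \ref{lem:rings}, $\beta$ is surjective.

The ramification divisor $E$ of $\beta$ is a canonical divisor of $W$. If $W$ is of general type then $E_{\red}$ is big. Choose a reduced hypersurface section $D\subset H$ containing $\beta (E)$, such that the image of each component of $E$ contracted by $\beta$ lies on at least two components of $D$. Then $\beta ^*D\geq 2E_{\red}$, and so $\beta ^*D-(\beta ^*D)_{\red}\geq E_{\red}$. By Lemma \ref{lem:smt},
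\[
h_{\beta ^*D}(w)=\overline{N}_{\beta ^*D}(w)\leq h_{(\beta ^*D)_{\red}}(w)\leq h_{\beta ^*D}(w)-h_{E_{\red}}(w).
\]
This is impossible, since $h_{E_{\red}}(w)>0$.
\end{proof}

\section{Proof of part (3): the Albanese step}
The first two parts combine to give the following statement, in which $X$ need not be of general type.

\begin{proposition}\label{prop:alb}
Suppose the general fibre of $\pi$ is of general type and of maximal Albanese dimension. If the union of the entire curves in $X$ is Zariski dense, then $B$ has genus one, and $X\times _BB'$ has maximal Albanese dimension for some finite \'etale cover $B'\to B$.
\end{proposition}
\begin{proof}
By part (2), the $C$-moderate curves are Zariski dense for some $C$. In particular $B$ has genus one. After an \'etale base change we have the decomposition \eqref{eqn:split}.

Suppose $A'\neq 0$, and let $\alpha '$ be the rational map from $X$ to a projective model of $A'$ induced by $\alpha$. It is nonconstant on the generic fibre of $\pi$, so its image has dimension at least two. For $f$ not contained in a fixed proper closed subset, $T_{\alpha '\circ f}\leq C'T_f+O(1)$, with $C'$ independent of $f$. Thus if $f$ is $C$-moderate, then $\alpha '\circ f$ is $(CC'+1)$-moderate. By part (1) these images lie in a finite union of algebraic curves, which contradicts density. So $A'=0$, and $X$ maps generically finitely to the complex abelian variety $B\times A_c$.
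\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} part (3)]
As $X$ is of general type, so is the general fibre of $\pi$. Suppose the entire curves are Zariski dense. By Proposition \ref{prop:alb} we may assume that $X$ itself has maximal Albanese dimension. This case is known \cite{Yam15}, and it also follows from part (2). Indeed, apply part (2) to the projection $X\times B_2\to B_2$, where $B_2$ is a curve of genus two. There are no moderate curves, so all entire curves lie in a proper closed subset of $X\times B_2$. Restricting to a general fibre gives a contradiction.
\end{proof}

\section{Elliptic curves detect hyperbolicity}
We finish by proving Corollary \ref{cor:hyp}. By Brody's theorem \cite{Bro}, $X$ is Kobayashi hyperbolic exactly when it contains no entire curve. A curve of geometric genus one is the image of an entire curve, so the corollary reduces to the following.

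\begin{proposition}
Under the hypotheses of Corollary \ref{cor:hyp}, the Zariski closure of any entire curve in $X$ is a curve of geometric genus one.
\end{proposition}
\begin{proof}
Let $V$ be the closure. By hypothesis it dominates $B$, so if it is a curve then it has geometric genus one. Suppose $\dim V\geq 2$. Let $W\to V$ be a resolution, and let $W\to B_1\to B$ be the Stein factorisation. The entire curve lifts to $W$.

A general fibre of $W\to B_1$ is birational to a subvariety of a general fibre of $\pi$. The normalisation of this subvariety is finite over an abelian variety and contains no entire curve. By Kawamata \cite[Theorem 13]{Kaw81}, a normal projective variety finite over an abelian variety has a finite \'etale cover which is the product of an abelian variety and a variety of general type. Here the abelian factor must be trivial. So the general fibre of $W\to B_1$ is of general type and of maximal Albanese dimension.

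By Proposition \ref{prop:alb}, after an \'etale base change $B_1$ has genus one and $W$ has maximal Albanese dimension. Such a variety, if it contains a Zariski dense entire curve, is birational to an abelian variety \cite{NWY07}. A rational map from an abelian variety to $B_1$ is a homomorphism up to translation. The general fibre of $W\to B_1$ is therefore birational to an abelian variety of positive dimension, contradicting the previous paragraph.
\end{proof}

\end{document}
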